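\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\newcommand\bG{{\mathbf G}}
\newcommand\bH{{\mathbf H}}
\newcommand\bB{{\mathbf B}}
\newcommand\bL{{\mathbf L}}
\newcommand\bS{{\mathbf S}}
\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}
\newcommand\BZ{{\mathbb Z}}
\newcommand\CA{{\mathcal A}}
\newcommand\CB{{\mathcal B}}
\newcommand\CC{{\mathcal C}}
\newcommand\CE{{\mathcal E}}
\newcommand\CL{{\mathcal L}}
\newcommand\CO{{\mathcal O}}
\newcommand\CR{{\mathcal R}}
\newcommand\CS{{\mathcal S}}
\newcommand\CT{{\mathcal T}}
\newcommand\fX{{\mathfrak X}}
\newcommand\one{{\mathbf 1}}
\newcommand\inv{^{-1}}
\newcommand\ev{{\mathrm{ev}}}
\newcommand\genby[1]{\langle#1\rangle}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Sh{Sh}
\DeclareMathOperator\Tr{Tr}
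\DeclareMathOperator\pr{pr}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\Spin{Spin}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}

\title{Jordan decomposition commutes with all Shintani descents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\mathbf G$ be a connected reductive group with a Frobenius root $F$, and
let $s$ be a rational semi-simple element of the dual group. Digne and Michel
conjectured that the Shintani twisting preserves the span of the geometric
Lusztig series of $s$, and that a suitable Jordan decomposition carries it to
the Shintani twisting of the disconnected group $C_{\mathbf G^*}(s)$. They
proved this in type $A_{n-1}$ for $n$ prime. We prove both conjectures for
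every $\mathbf G$ and $F$, with no condition on the centre, the characteristic
or $q$. More generally, the Jordan decompositions for the powers of $F$ can be
chosen so as to commute with all Shintani descents between these powers.
\end{abstract}
\maketitle

\section{Shintani descent on commuting pairs}\label{pairs}
We use Deshpande's description of Shintani descent \cite{De}, as in
\cite[Section 1]{DM}. Let $\bH$ be a reductive group over
$\overline{\mathbb F}_p$, possibly disconnected, with a Frobenius root $F$. Put
$\Gamma=\bH\rtimes\genby F$. The elements of $\Gamma_a=\bH F^a$ are said to
have degree $a$. Let $\CR_{a,b}$ be the set of commuting pairs in
$\Gamma_a\times\Gamma_b$. For $a>0$, let $\CC_{a,b}$ be the space of complex
functions on $\CR_{a,b}$ which are invariant under conjugation by $\Gamma$.

A matrix $\left(\begin{smallmatrix}i&j\\m&n\end{smallmatrix}\right)\in\SL_2(\BZ)$
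gives a bijection $(u,v)\mapsto(u^iv^m,u^jv^n)$ from $\CR_{a,b}$ to some
$\CR_{a',b'}$. When $a,a'>0$ we call the resulting isomorphism
$\CC_{a',b'}\to\CC_{a,b}$ a \emph{Shintani descent}. For instance, the norm map
from the classes of $\bH^{F^m}F$ to those of $\bH^F$ is
$(u,v)\mapsto(v,u\inv v^m)$. For $b\ge0$ we put
$$D_{a,b}:\CC_{a+b,b}\to\CC_{a,b},\qquad(D_{a,b}\psi)(u,v)=\psi(uv,v).$$
The \emph{Shintani twisting} is $\Sh=D_{1,0}$.

For $u\in\Gamma_a$ the group $E_u=C_\Gamma(u)/\genby u$ is finite and contains
$\bH^u$. Let $\CC_a$ be the direct sum, over the $\Gamma$-classes of such $u$,
of the spaces of class functions on $E_u$. An element of $E_u$ of degree $b$
modulo $a$ has a unique lift to $\Gamma_b$, hence
$\CC_a=\bigoplus_{b\bmod a}\CC_{a,b}$. Here $\CC_{a,b}$ is identified with
$\CC_{a,a+b}$ by the descent $(u,v)\mapsto(u,uv)$. We write $\pr_b$ for the
projection on $\CC_{a,b}$, and $\Res$ for the restriction from the groups $E_u$
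to the groups $\bH^u$. The space $\CC_1$ is the space $\CC(\bH,F)$ of
\cite{DM}. If $\bH$ is connected, $\CC_a$ is the space of class functions on
$\bH^{F^a}\rtimes\BZ/a\BZ$.

\begin{lemma}\label{Euclid}
Every Shintani descent is a composite of maps $D_{a,b}^{\pm1}$ and of
identifications $\CC_{a,b}=\CC_{a,b\pm a}$.
\end{lemma}
\begin{proof}
By Euclid's algorithm these maps connect $(a,b)$ to $(g,0)$, where
$g=\gcd(a,b)$. The stabiliser of $(g,0)$ in $\SL_2(\BZ)$ is generated by the
matrix of $D_{g,0}$.
\end{proof}

We shall also allow $F$ to be the \emph{inverse} of a Frobenius root. The map
$(u,v)\mapsto(u\inv,v\inv)$ identifies the spaces attached to $F$ and to
$F\inv$. It commutes with all descents and sends irreducible characters to
irreducible characters. We use it to transport all notions from $F\inv$ to $F$.

\section{Results}
Let $\bG$ be a connected reductive group with a Frobenius root $F$, let
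$(\bG^*,F^*)$ be its dual, let $s\in\bG^{*F^*}$ be semi-simple, and put
$\bH_s=C_{\bG^*}(s)$. The geometric series $\CE(\bG^F,(s))$ is a union of
rational series, one for each rational form $\bH_s^u$, where $u$ runs over the
$\bH_s$-classes in $\bH_sF^*$. The unipotent characters of $\bH_s^u$ are the
constituents of the $R_{\bT^*}^{\bH_s}(1):=\Ind R_{\bT^*}^{\bH_s^0}(1)$. A
\emph{Jordan decomposition} is a bijection from each of these rational series
to the corresponding set $\CE(\bH_s^u,1)$ of unipotent characters, whose linear
extension sends $\varepsilon_\bG R^\bG_{\bT^*}(s)$ to
$\varepsilon_{\bH_s^0}R_{\bT^*}^{\bH_s}(1)$ for every rational maximal torus
$\bT^*$ of that form.

\begin{definition}
For $a\ge1$, let $\CE_a(\bG,s)$ be the set of irreducible characters of
$\bG^{F^a}\rtimes\BZ/a\BZ$ lying over $\CE(\bG^{F^a},(s))$. Let
$\CE_a(\bH,1)$ be the set of irreducible characters of the groups $E_u$,
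$u\in\Gamma_a$, lying over $\CE(\bH^u,1)$. We denote by $\CC_{a,b}(\bG,s)$ and
$\CC_{a,b}(\bH,1)$ the images by $\pr_b$ of their spans.
\end{definition}
These sets are stable under multiplication by the characters of $\BZ/a\BZ$, so
their spans are stable under $\pr_b$.

\begin{theorem}\label{main}
Let $\bG$, $F$ and $s$ be arbitrary.
\begin{enumerate}
\item The group $\bH_s$ satisfies condition \textup{(*)} of \cite{DM}: the
elements of $\bH_s/\bH_s^0$ have pairwise commuting lifts, those of the
$F^*$-stable elements being $F^*$-stable.
\item Every Shintani descent maps $\CC_{a',b'}(\bG,s)$ onto $\CC_{a,b}(\bG,s)$.
For any reductive group $\bH$, it maps $\CC_{a',b'}(\bH,1)$ onto
$\CC_{a,b}(\bH,1)$.
\item There exist, for all $a\ge1$, a Jordan decomposition $J^0_a$ of
$\CE(\bG^{F^a},(s))$ and a bijection $J_a:\CE_a(\bG,s)\to\CE_a(\bH_s,1)$ with
$\Res\circ J_a=J^0_a\circ\Res$, such that the $J_a$, extended linearly, map
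$\CC_{a,b}(\bG,s)$ onto $\CC_{a,b}(\bH_s,1)$ and commute with all Shintani
descents.
\end{enumerate}
\end{theorem}
For $\Sh=D_{1,0}$ this gives the two conjectures of \cite[Section 2]{DM}.

The first conjecture, that $\Sh$ preserves geometric series, is deduced in
\cite{DM} from \cite{Sh,Bo} for a connected centre in almost good
characteristic, and for type $A$ under restrictions on $q$. The second is
proved there in type $A_{n-1}$ with $n$ prime, and we know of no later progress
on the commutation statement. Part (1) complements \cite{CS,DM2}, where it is
shown that $\bH_s$ and $\bH_s^{F^*}$ are each a semidirect product.

Our main input is the description by Lusztig and Yun \cite{LY} of monodromic
Hecke categories by Soergel bimodules. It was used in \cite{LY} to construct
Jordan decompositions; see also \cite{E2}. Representations of $\bG^F$ are
described as a categorical centre or trace in \cite{L,E1,GRV}, and Proposition
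\ref{coend} is an additive version of such results. Proposition \ref{swap} is
modelled on the secondary trace formula of \cite{BN}. Related ideas are applied
to Deligne--Lusztig characters and character sheaves in \cite{GRV}. Eteve
\cite{E3} makes $q$ an indeterminate in the trace of a Hecke category and
applies Tits' deformation theorem, as we do in Section \ref{comparison}; see
also \cite{Re}. What we add is a formula for Shintani descent in these terms
(Proposition \ref{descent}), and a proof that its matrix does not depend on the
indeterminate (Proposition \ref{constant}). The latter is needed because $\bG$
corresponds to the value $q$, whereas $\bH_s$ corresponds to $q\inv$.

\section{Condition (*)}
\begin{proof}[Proof of Theorem \ref{main}(1)]
We write $F$ for $F^*$. Let $\hat\bG$ be the simply connected cover of the
derived group of $\bG^*$, and let $\hat s\in\hat\bG$ map into $sZ\bG^*$. The
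group $\hat\bH=\{x\in\hat\bG\mid[x,\hat s]\in Z\hat\bG\}$ is $F$-stable. Its
identity component is $C_{\hat\bG}(\hat s)$, and $x\mapsto[x,\hat s]$ embeds
$\hat A=\hat\bH/\hat\bH^0$ equivariantly in $Z\hat\bG$. The group
$\bH_s/\bH_s^0$ is an $F$-stable subgroup of $\hat A$, whose preimage in
$\hat\bH$ maps into $\bH_s$. So it suffices to prove (*) for $\hat\bH$.

If $F$ permutes $m$ simple factors cyclically, we choose lifts in one factor
for $F^m$ and transport them to the others by $F,\dots,F^{m-1}$. We may thus
assume that $\hat\bG$ is quasi-simple. If $\hat A$ is cyclic and $\hat A^F$ is
$1$ or $\hat A$, we take the powers of a lift of a generator, chosen $F$-stable
in the second case. Two cases remain.

Let $\hat\bG=\SL_n$, and let the scalar $\zeta$, of order $e$, generate
$\hat A^F$. The matrices $y$ such that $y\hat sy\inv=\zeta\hat s$ and
$y^e=(-1)^{e-1}$ permute the eigenspaces of $\hat s$ in cycles of length $e$.
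They have determinant $1$ and form a single $\hat\bH^0$-class, which is stable
under $F$ and $\hat\bH$. Hence this class contains an $F$-stable element $y$,
and $C_{\hat\bH}(y)$ contains a lift $x$ of a generator of $\hat A$. We lift
$\hat A^F$ by powers of $y$, and the other elements by powers of $x$.

Let $\hat\bG=\Spin(V)$ with $\dim V=2n\ge8$ and $|\hat A|=4$, so that $p$ is
odd. If $F$ induces a triality then $\hat A^F=1$, and $F$ is to be ignored in
what follows. Otherwise we may assume that $F$ comes from a rational structure
on $V$. Let $z$ generate the kernel of $\Spin(V)\to\SO(V)$. Since $z\in\hat A$,
the eigenspaces $V_1$ and $V_{-1}$ of $\hat s$ are non-zero. They have even
dimension and are permuted by $F$ and $\hat\bH$, and they are exchanged by the
elements of any component $\alpha\in\hat A-\genby z$.

The group $\hat\bH^0$ is transitive on the pairs of unit vectors
$(v,v')\in V_1\times V_{-1}$. So the Clifford products $vv'$ form one
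$F$-stable $\hat\bH^0$-class, which lies in the component $z$. Choose $y=vv'$
fixed by $F$. Right multiplication by $y$ induces on the plane
$\genby{v,v'}$ the rotation $v\mapsto v'\mapsto-v$. The elements of $\alpha$
which induce this rotation commute with $y$. They form a coset of the fixator
of $v$ and $v'$ in $\hat\bH^0$, and this coset is $F$-stable if $\alpha$ is.
The fixator is connected. Indeed it is the preimage of a product of special
orthogonal and general linear groups of total rank $n-2>0$, and this product
contains a group $\SO_2$ whose preimage is connected. Hence the coset contains
an element $x$ which is $F$-stable if $\alpha$ is. We take the lifts
$1,x,y,xy$.
\end{proof}

\section{Shintani descent of traces}\label{traces}
We return to the setting of Section \ref{pairs}. Complexes are constructible,
with coefficients in $k=\overline{\mathbb Q}_\ell$, which we identify with
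$\mathbb C$. Traces on complexes are alternating traces. We replace varieties
by their perfections. This does not change \'etale sheaves, and makes $\Gamma$
a group scheme. The words smooth and \'etale refer to perfections of such
morphisms. Lang's theorem is used in the following form:
\begin{equation}\label{Lang}
\Gamma_b\times\Gamma_a\to\Gamma_a\times\Gamma_a,\quad(g,u)\mapsto(u,gug\inv),
\quad\text{is \'etale if }a\ne0.
\end{equation}
For a complex $A$ on a smooth space we put $\bar A=R\mathcal Hom(A,k)$, and
call $A\otimes\bar A\to k$ the contraction. By \cite[III, 3.1]{SGA5} it induces
an isomorphism $\bar A\boxtimes B\simeq R\mathcal Hom(\pr_1^*A,\pr_2^*B)$.
Hence, for a closed immersion $i$ into the product, it induces bijections
\begin{equation}\label{Kunneth}
\Hom(C,i^!(\bar A\boxtimes B))\simeq\Hom(i^*\pr_1^*A\otimes C,i^!\pr_2^*B).
\end{equation}
This also holds for equivariant complexes, and after an \'etale base change.

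Let $\bB=\bU\rtimes\bT$ be a Borel subgroup of $\bH^0$, with $\bB$ and $\bT$
stable by $F$. Fix $N$ prime to $p$, and let $P=\bU\rtimes\bT\to\bB$ be the
covering obtained from the $N$-th power map of $\bT$. Let $\mu$ be its kernel.
The stack $Y=[\Gamma/P]$ is the disjoint union of the $Y_i=[\Gamma_i/P]$. These
are $\mu$-gerbes over smooth projective varieties of dimension
$d=\dim\bH/\bB$. We write $\int_y$ for the direct image along a variable
$y\in Y_i$. Since $P$ is connected we can fix a \emph{$\Gamma$-equivariant}
isomorphism of $k[2d]$ with the dualising complex of $Y$. It gives integration
maps $\int_yk[2d]\to k$.

A \emph{kernel} of degree $a$ is a complex on $\fX_a=[P\backslash\Gamma_a/P]$.
We view it as a $\Gamma$-equivariant complex $A(x,y)$ on $Y\times Y$, through
$(x,y)\mapsto x\inv y$. Kernels form a monoidal category for
$(A*B)(x,z)=\int_yA(x,y)\otimes B(y,z)$. The unit $\one$ is the direct image of
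$k$ by the diagonal. Put $A^\vee(y,x)=\bar A(x,y)[2d]$. Restriction to the
diagonal, contraction and integration give maps $\ev:A*A^\vee\to\one$ and
$\ev':A^\vee*A\to\one$.

By adjunction, a morphism $g:C\to A^\vee*B$ is the same as a morphism
$$C(y,z)\to\bar A(x,y)\otimes B(x,z)[2d].$$
The morphism $f=(\ev*1)(1*g):A*C\to B$ is then adjoint to its contraction
$A(x,y)\otimes C(y,z)\to B(x,z)[2d]$. By \eqref{Kunneth}, $g\mapsto f$ is
bijective. Thus $\ev$ makes $A^\vee$ a dual of $A$, and so does $\ev'$ on the
other side.

For $X$ of degree $a$, let $\CT^i(X)$ be the complex on $\Gamma_a$ with stalks
$$\CT^i_u(X)=\int_{y\in Y_i}X(y,uy).$$
An element $v\in\Gamma_b$ maps $\CT^i_u(X)$ to $\CT^{i+b}_{vuv\inv}(X)$, and
all the maps below commute with this action. The change of variable $x'=ux$ in
$\int_{x,y}A(x,y)\otimes B(y,ux)$ gives natural isomorphisms
$c_{A,B}:\CT^i(A*B)\to\CT^{i+\deg A}(B*A)$. They satisfy
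\begin{equation}\label{cyclic}
c_{A*A',B}=c_{A',B*A}\,c_{A,A'*B},\qquad c_{\one,X}=1,\qquad
c_{X,\one}=u\ \text{ on }\CT^i_u(X).
\end{equation}

\begin{definition}
Let $f:A*B\to B'*A$, and let $f^\natural:B\to A^\vee*B'*A$ correspond to it by
duality. We put
$$e_f=\CT(1*\ev)\,c_{A^\vee,B'*A}\,\CT(f^\natural):\CT^i(B)\to\CT^{i-\deg A}(B').$$
If $B'=B$, let $f^\flat:A\to B*A*B^\vee$ correspond to $f$, and put
$$e'_f=\CT(\ev'*1)\,c\inv_{B^\vee,B*A}\,\CT(f^\flat):\CT^i(A)\to\CT^{i+\deg B}(A).$$
\end{definition}

\begin{lemma}\label{formal}
\begin{enumerate}
\item For $\alpha:A\to A'$ and $f:A'*B\to B'*A$ we have
$e_{f(\alpha*1)}=e_{(1*\alpha)f}$.
\item We have $e_{f'}e_f=e_{(f'*1)(1*f)}$. If $A=\one$ then $e_f=\CT(f)$.
\item For $f:K*X\to X*K$ we have $e_{1_K*f}=c_{K,X}\inv\CT(f)$ and
$e'_{f*1_X}=c_{X,K}\CT(f)$ on $\CT(K*X)$.
\item If $f$ is the identity of $X*X$, then $e_f=u\inv$ on $\CT^i_u(X)$.
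\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (2) follow from the naturality of $c$, from \eqref{cyclic}, and
from the fact that $A^\vee*A'^\vee$ is a dual of $A'*A$. For (3), let
$\eta:\one\to K^\vee*K$ be the coevaluation. Then $(1*f)^\natural=\eta*f$, so
$e_{1*f}=j\,\CT(f)$ with $j=\CT(1*1*\ev)\,c_{K^\vee,K*X*K}\,\CT(\eta*1*1)$. By
naturality and \eqref{cyclic},
$$c_{K,X}\,j=\CT\bigl((1_X*\ev*1_K)(1_{X*K}*\eta)\bigr)=1.$$
The formula for $e'$ is symmetric. Part (4) is the case of (3) where the second
object is $\one$.
\end{proof}

We now describe $e_f$ as a cohomological correspondence. Let
$f:A*B\to B'*A'$, with $\deg A'=\deg A$ and $\deg B'=\deg B$. Let $\Omega$ be
the variety of quadruples $(g_1,g_2,g_3,g_4)$ having the degrees of
$A,B,B',A'$, and let $\Sigma\subset\Omega$ be defined by $g_1g_2=g_3g_4$. On
$\Sigma$ we write
$$g_1=y_0\inv y_1,\quad g_2=y_1\inv y_3,\quad g_3=y_0\inv y_2,\quad g_4=y_2\inv y_3.$$
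The right translations of the $y_j$ give an action of $P^4$ on $\Sigma$, and by
the same formulae on $\Omega$. An index $j$ will denote the pull-back by $g_j$.
By adjunction and base change, $f$ and $f^\natural$ are the same as
$P^4$-equivariant morphisms on $\Sigma$,
$$\tilde f:A_1\otimes B_2\to B'_3\otimes A'_4[2d],\qquad
\tilde f^\natural:B_2\to\bar A_1\otimes B'_3\otimes A'_4[2d].$$
We saw above that $\tilde f$ is the contraction of $\tilde f^\natural$.

Let $\Omega'\supset\Sigma'$ be the loci where $g_1=g_4$, with the action of the
diagonal subgroup $P^2\subset P^4$ preserving this equation. The stack
$[\Sigma'/P^2]$ classifies the triples $(u,y_0,y_1)$ modulo $\Gamma$, where
$y_2=uy_0$ and $y_3=uy_1$. Assume $A'=A$. Restricting $\tilde f^\natural$ to
$\Sigma'$ and contracting $\bar A_1$ with $A_4$ gives
$\tilde e_f:B_2\to B'_3[2d]$.

\begin{lemma}\label{kernel}
The map $e_f$ is the composite of pull-back, $\tilde e_f$ and integration:
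\begin{multline*}
\int_{y_1}B(y_1,uy_1)\to\int_{y_0,y_1}B(y_1,uy_1)\\
\to\int_{y_0,y_1}B'(y_0,uy_0)[2d]\to\int_{y_0}B'(y_0,uy_0).
\end{multline*}
\end{lemma}
\begin{proof}
The map $\CT(f^\natural)$ is the pull-back followed by the restriction of
$\tilde f^\natural$ to $y_3=uy_1$. Its target is
$\int_{y_0,y_1,y_2}\bar A(y_0,y_1)\otimes B'(y_0,y_2)\otimes A(y_2,uy_1)[2d]$.
The map $c$ rewrites the first factor as $\bar A(uy_0,uy_1)$. Then $\ev$
restricts to $y_2=uy_0$, contracts, and integrates over $uy_1$. By
$\Gamma$-invariance this is the same as integrating over $y_1$.
\end{proof}
In the same way $e'_f$ is obtained from $f^\flat$ by restricting to $g_2=g_3$
and contracting $\bar B_2$ with $B_3$.

\begin{proposition}\label{swap}
Let $f:A*B\to B*A$, where $A$ and $B$ have non-zero degrees. Let
$u\in\Gamma_{\deg B}$ and $v\in\Gamma_{\deg A}$ commute. Then for all $i$
$$\Tr(e_fv\mid\CT^i_u(B))=\Tr(u\inv e'_f\mid\CT^i_v(A)).$$
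\end{proposition}
\begin{proof}
Let $\Omega''\supset\Sigma''$ be the loci where $g_1=g_4$ and $g_2=g_3$, with
the diagonal action of $P$. The stack $[\Sigma''/P]$ classifies the triples
$(u,v,y_0)$ with $uv=vu$, modulo $\Gamma$; here $y_1=vy_0$ and $y_2=uy_0$.

By \eqref{Lang} the map $(g_2,g_3)$ is \'etale on $\Sigma'$. So by
\eqref{Kunneth}, $\tilde e_f$ is the contraction of a unique class
$\kappa\in H^{2d}_{P^2}(\Sigma',\bar B_2\otimes B_3)$. Restricting $\kappa$ to
$\Sigma''$ and contracting gives a class $\xi\in H^{2d}_P(\Sigma'',k)$. For
fixed $u$ the map $y\mapsto y\inv uy$ from $Y$ to $\fX_{\deg B}$ is smooth, so
$\bar B(y,uy)[2d]$ is the Verdier dual of $B(y,uy)$. By Lemma \ref{kernel},
$\kappa$ restricts at $u$ to the K\"unneth class of $e_f$. Poincar\'e duality
gives
$$\Tr(e_fv\mid\CT^i_u(B))=\int_{y_0\in Y_i}\xi(u,v,y_0).$$
The other trace is likewise the integral over $y_0\in Y_i$ of the class $\xi'$
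obtained by exchanging the roles of $A$ and $B$. We show that $\xi=\xi'$.

Let $n=\dim\bH$. Let $\nu\in H^{2n}_{P^4,\Sigma}(\Omega,k)$ be the pull-back by
$g_1g_2g_4\inv g_3\inv$ of the equivariant Thom class of the point $1\in\bH$.
Let $\nu'$ and $\nu''$ be its restrictions to $\Omega'$ and $\Omega''$. If
$\iota:\Sigma\to\Omega$ is the inclusion, the product with $\nu$ is a
transformation $\iota^*\to\iota^![2n]$. By \eqref{Kunneth} there is a unique
class
$$\sigma\in H^{2n+2d}_{P^4,\Sigma}(\Omega,\bar A_1\otimes\bar B_2\otimes B_3\otimes A_4)$$
whose contraction with $A_1\otimes B_2$ is $\nu\tilde f$. Its contraction with
$B_2$ alone is $\nu\tilde f^\natural$. Indeed both have the same contraction
with $A_1$, and \eqref{Kunneth} applies again.

Restrict $\sigma$ to $\Omega'$ and contract $\bar A_1$ with $A_4$. The
resulting class has contraction $\nu'\tilde e_f$ with $B_2$, so it equals
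$\nu'\kappa$ by \eqref{Kunneth} on $\Omega'$. Restricting further to $\Omega''$
and contracting $\bar B_2$ with $B_3$, we get $\nu''\xi$. Performing the two
steps in the other order gives the same class, hence $\nu''\xi=\nu''\xi'$. By
\eqref{Lang} the commutator map $\Omega''\to\bH$ is smooth. So $\nu''$ is a
Thom class of $\Sigma''$ in $\Omega''$, and the product with it is injective.
\end{proof}

\begin{definition}
A \emph{triple} of type $(a,b)$, where $a>0$, is $\tau=(K,X,f)$ with
$\deg X=a$, $\deg K=b$ and $f:K*X\to X*K$. We define $Z(\tau)\in\CC_{a,b}$ by
$$Z(\tau)(u,v)=\frac1a\sum_{i\bmod a}\Tr(e_fv\mid\CT^i_u(X)).$$
If $b\ge0$ we put $\tau^+=(K,K*X,1_K*f)$, a triple of type $(a+b,b)$.
\end{definition}
The summand depends only on $i$ modulo $\gcd(a,b)$, since $u$ and $v$ commute
with $e_fv$.

\begin{proposition}\label{descent}
For $\tau$ of type $(a,b)$ with $b\ge0$ we have $D_{a,b}Z(\tau^+)=Z(\tau)$.
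For any triple $\tau'=(K,X',f')$ of type $(a+b,b)$ there is a triple
$\tau=(K,K^\vee*X',f)$ such that $Z(\tau')=Z(\tau^+)$.
\end{proposition}
\begin{proof}
Let $g=f*1_X:(K*X)*X\to X*(K*X)$. By Lemma \ref{formal}(2) and (4) we have
$e_g=e_fu\inv$ on $\CT_u(X)$. By Lemma \ref{formal}(3) and \eqref{cyclic} we
have $e'_g=c_{X,K}c_{K,X}e_{1*f}=uv\,e_{1*f}$ on $\CT_{uv}(K*X)$. Proposition
\ref{swap}, applied to $g$ and the pair $(u,uv)$, therefore reads
$$\Tr(e_fv\mid\CT^i_u(X))=\Tr(e_{1*f}v\mid\CT^i_{uv}(K*X)).$$
Averaging over $i$ gives the first assertion.

For the second, take $f=f'^\natural(\ev*1_{X'})$ and put $h=1_K*f'^\natural$.
By Lemma \ref{formal}(2) we have $e_{1*f}=e_h\CT(\ev*1)$ and
$e_{f'}=\CT(\ev*1)e_h$. So the traces agree.
\end{proof}

\section{Lusztig series}\label{series}
Let $\tilde W=N_\Gamma(\bT)/\bT$ and $V=X(\bT)\otimes k$. Fix a character
$\lambda$ of $\mu$ whose stabiliser $\tilde W_\lambda$ contains an element of
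degree $1$. We only consider two cases: either $\bH$ is connected, or $N=1$. In
the first case $\lambda$ corresponds to an element $s$ of the dual torus with
$s^N=1$.

Let $W_\lambda$ be the part of degree $0$ of $\tilde W_\lambda$. Let $W^0$ be
the Weyl group of the roots whose coroots are killed by $\lambda$. Then
$\tilde W_\lambda=W^0\rtimes\Lambda$, where $\Lambda$ stabilises the positive
chamber of $W^0$. Let $l^0$ be the length function of $W^0$, extended by $0$ on
$\Lambda$, and let $l(w)=\dim\bB w\bB/\bB$.

The kernels on which $\mu\times\mu$ acts by $(\lambda,\lambda\inv)$ form a
direct factor stable under $*$ and $\vee$. Its unit $\one_\lambda$ has
$\End^\bullet(\one_\lambda)=R:=\mathrm{Sym}\,V$, with $V$ in degree $2$. In this
factor $\bB w\bB$ carries one irreducible local system $\CL_w$ if
$w\in\tilde W_\lambda$, and none otherwise. Let $\Delta_w$, $I_w$ and $\nabla_w$
be the extension by zero, the intermediate extension and the direct image of
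$\CL_w[l(w)-l^0(w)]$. The space $\Hom^\bullet(\Delta_w,\nabla_{w'})$ is zero
for $w\ne w'$. For $w=w'$ it is $R$, and the left action of $\beta\in V$ equals
the right action of $w\inv\beta$.

Call a kernel $\Delta$-even if it is an iterated extension of even shifts of
the $\Delta_w$, and define $\nabla$-even similarly. Let $\CS$ be the category
of direct sums of even shifts of the $I_w$, with the graded spaces
$\Hom^\bullet$ as morphisms. Let $\CS_a$ be its part of degree $a$.

\begin{theorem}[Lusztig--Yun]\label{LY}
\begin{enumerate}
\item For $\omega\in\Lambda$ we have $\Delta_\omega=I_\omega=\nabla_\omega$.
Convolution with this kernel on either side is an equivalence, which multiplies
by $\omega$ the indices of the $\Delta_w$, $I_w$ and $\nabla_w$.
\item Each $I_w$ is $\Delta$-even and $\nabla$-even, and convolution with $I_w$
on either side preserves each of these properties. In the Grothendieck group,
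$[I_w]=\sum_{w'\in W^0w}P_{w',w}(1)[\Delta_{w'}]$, where the $P_{w',w}$ are the
Kazhdan--Lusztig polynomials of $W^0\rtimes\Lambda$.
\item Let $\Theta=I_{w_0}$, with $w_0$ the longest element of $W^0$. Up to a
scalar there is a unique non-zero morphism $\epsilon:\Theta\to\one_\lambda$,
and $\Theta$ has a unique coalgebra structure with counit $\epsilon$. The
functor $\Hom^\bullet(\Theta,-)$ is a monoidal equivalence from the part of
$\CS$ indexed by $W^0$ to the category $\mathrm{SBim}$ of evenly graded Soergel
bimodules for $(W^0,V)$. It sends $I_w$ to the indecomposable bimodule indexed
by $w$.
\end{enumerate}
\end{theorem}
See \cite[Section 5]{LY} for (1) and \cite[Sections 6--8]{LY} for (3). Part (2)
reduces to the classical case $\lambda=1$ by (1) and \cite[Section 9]{LY}.
These results are stated there for $\bH^0$. The other components of $\Gamma$
are translates of $\bH^0$ by elements normalising $\bT$ and $\bB$, so (1)
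extends to them. By (2) and the decomposition theorem, $\CS$ is stable under
$*$ and its morphisms have even degrees. It is also stable under $\vee$.

For $w$ of degree $a>0$, let $\rho_w$ be the virtual character of the groups
$\bH^u$ afforded by $\CT^0(\Delta_w)$. This complex is the cohomology with
compact support of a Deligne--Lusztig variety. Let $\bT^*_w$ be the torus dual
to $(\bT,w)$. With the appropriate sign in the correspondence between $\lambda$
and $s$, we have in our two cases
\begin{equation}\label{rho}
\rho_w=(-1)^{l(w)-l^0(w)}R^\bH_{\bT^*_w}(s),\qquad\text{resp.}\qquad
\rho_w=R^\bH_{\bT_w}(1).
\end{equation}
In both cases the orthogonality formula \cite[6.8]{DL} gives
\begin{equation}\label{orth}
\langle\rho_w,\rho_{w'}\rangle=|\{x\in W_\lambda\mid xwx\inv=w'\}|.
\end{equation}
Put $X_a=\bigoplus_{\deg w=a}I_w$. By Theorem \ref{LY}(2) and the disjointness
theorem \cite[6.2]{DL}, the constituents of $\CT^0(X_a)$ are exactly the
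elements of $\CE(\bH^{F^a},(s))$, resp.\ of the sets $\CE(\bH^u,1)$.

For $X,X'\in\CS_a$ let $\CA_b(X,X')$ be the quotient of
$\bigoplus_{K\in\CS_b}\Hom^\bullet(K*X,X'*K)$ by the relations
$[f(\alpha*1)]=[(1*\alpha)f]$. These are the morphism spaces of the horizontal
trace of $\CS$, in the sense of \cite{BHLZ}.

\begin{proposition}\label{coend}
For $a>0$, the map $[f]\mapsto e_f$ is an isomorphism
$$\CA_b(X,X')\to\Hom^\bullet_\bH(\CT^b(X),\CT^0(X')).$$
\end{proposition}
The right side is the sum, over the $\bH$-classes of $u\in\Gamma_a$, of the
spaces of $\bH^u$-morphisms between the cohomologies of the stalks at $u$.
\begin{proof}
For a complex $M$ on $\fX_b\times\fX_b$, let $M_{14}$ be its pull-back by
$(g_1,g_4)$, and put
$$h(M)=\Hom^\bullet_{[\Sigma/P^4]}(X_2,M_{14}\otimes X'_3[2d]).$$
Then $h(\bar K\boxtimes K')=\Hom^\bullet(K*X,X'*K')$. Let $\delta$ be the
diagonal of $\fX_b$. Its base change to $[\Sigma/P^4]$ is $[\Sigma'/P^2]$. As
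$g_1,g_3,g_4$ are independent coordinates on $\Sigma$, the K\"unneth formula
and adjunction give
$$h(\delta_*k)=\Hom^\bullet_{[\Sigma'/P^2]}(X_2,X'_3[2d])=
\Hom^\bullet_\bH(\CT^b(X),\CT^0(X')).$$
By Lemma \ref{kernel}, the contraction $\bar K\boxtimes K\to\delta_*k$ induces
$f\mapsto e_f$.

Let $Q$ run over the complexes $\bar K\boxtimes K'$ with $K,K'\in\CS_b$. Let
$h'(M)$ be the coend over $Q$ of $\Hom^\bullet(Q,M)\otimes h(Q)$. It maps
naturally to $h(M)$. Since
$\Hom^\bullet(\bar K\boxtimes K',\delta_*k)=\Hom^\bullet(K',K)$, we have
$h'(\delta_*k)=\CA_b(X,X')$.

Call $M$ \emph{even} if $h(M)$ and all the $\Hom^\bullet(Q,M)$ vanish in odd
degrees. Call it \emph{good} if moreover $h'(M)\to h(M)$ is bijective. We must
show that $\delta_*k$ is good. On a triangle $M'\to M\to M''$ of even
complexes, $h$ is exact and $h'$ is right exact. Hence an extension of good
complexes is good. Also, if $M'$ and $M$ are good and $M''$ is even, then $M''$
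is good.

The complex $\bar\Delta_w\boxtimes\nabla_{w'}$ is even by Theorem \ref{LY}(2).
The complex $\bar I_w\boxtimes I_{w'}$ is good, being one of the $Q$. The fibre
of $\bar I_w\boxtimes I_{w'}\to\bar\Delta_w\boxtimes\nabla_{w'}$ is an iterated
extension of even shifts of complexes $\bar\Delta_x\boxtimes\nabla_{x'}$ with
smaller support. By induction, $\bar\Delta_w\boxtimes\nabla_{w'}$ is good.

Let $j_w$ be the inclusion of the stratum $w$ in $\fX_b$. Then $\delta_*k$ is
an iterated extension of even shifts of the $\delta_*j_{w*}k$. Only the summand
on which $\mu^4$ acts as on the $Q$ contributes to $h$ and $h'$. The stratum
$w$ is the classifying stack of an extension of $\bT\times\mu$ by a connected
unipotent group. So this summand of $\delta_*j_{w*}k$ is zero if
$w\notin\tilde W_\lambda$. Otherwise it is the direct image of
$(\bar\CL_w\boxtimes\CL_w)\otimes\pi_*k$, where $\pi$ is a $\bT$-torsor with
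Chern classes $\eta_i=\beta_i\otimes1-1\otimes\beta_i$. Here $(\beta_i)$ is a
basis of $X(\bT)$, acting on the left on each factor. Up to an even shift, this
summand is thus the last term of the sequence
$$M_0=\bar\Delta_w\boxtimes\nabla_w,\qquad
M_i=\mathrm{Cone}(\eta_i:M_{i-1}[-2]\to M_{i-1}).$$
All the $M_i$ are even, hence good, provided $(\eta_i)$ is a regular sequence
on $\Hom^\bullet(Q,M_0)$ and on $h(M_0)$.

The first module is free over $R\otimes R$. The second is
$\Hom^\bullet(\Delta_w*X,X'*\nabla_w)$. By Theorem \ref{LY}(2) it has a
filtration by bimodules whose quotients are shifts of
$\Hom^\bullet(\Delta_x,\nabla_x)=R$, with $\deg x=a+b$. On such a quotient
$\eta_i$ acts as $\beta_i-xw\inv\beta_i$. Since $xw\inv$ has degree $a\ne0$, it
has no eigenvalue of modulus $1$ on $V$. So these elements form a basis of $V$,
hence a regular sequence.
\end{proof}

Put $\CA_{a,b}=\CA_b(X_a,X_a)$. The product $[f'][f]=[(f'*1)(1*f)]$ makes
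$\bigoplus_{b\in\BZ}\CA_{a,b}$ an algebra. Let $\theta\in\CA_{a,a}$ be the
class of the identity of $X_a*X_a$. The defining relation with $\alpha=f$ shows
that $\theta$ commutes with $[f]$. The same relation, with $\alpha$ a
coevaluation, shows that the class of $X_a^\vee*X_a\to\one_\lambda\to
X_a*X_a^\vee$ is inverse to $\theta$. Let $\CA_a$ be the quotient algebra by
$\theta-1$. Thus $\CA_a\simeq\bigoplus_{b\bmod a}\CA_{a,b}$. This construction
uses only the monoidal structure of $\CS$.

Let $\bar\CT_u(X)$ be the space of coinvariants of $u$ in
$\bigoplus_iH^\bullet(\CT^i_u(X))$. These spaces are the representations of the
groups $E_u$ induced from $\CT^0(X)$. By Proposition \ref{coend}, Lemma
\ref{formal} and Frobenius reciprocity, $\CA_{a,0}$ is the endomorphism algebra
of $\CT^0(X_a)$, and $\CA_a$ is that of $\bar\CT(X_a)$. Both algebras are
therefore semi-simple.

Let $\CE_a$ denote $\CE_a(\bH,s)$, resp.\ $\CE_a(\bH,1)$. The simple
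$\CA_a$-modules are the spaces $\Hom(\chi,\bar\CT(X_a))$ for $\chi\in\CE_a$.
Let $\chi^\CA$ be the character of this module. Since $\CA_a$ is evenly graded,
the module lies in cohomological degrees of a single parity. Let
$\varepsilon_\chi=\pm1$ be the corresponding sign.

Let $\tau=(K,X,f)$ be a triple in $\CS$. Write $1_X=\sum_jp_ji_j$ with
homogeneous morphisms $i_j:X\to X_a$ and $p_j:X_a\to X$ of opposite degrees.
Put $[\tau]=\sum_j[i_j][f][p_j]\in\CA_a$. As $aZ(\tau)$ is the class function
$x\mapsto\Tr(e_fx\mid\bar\CT_u(X))$, we get
\begin{equation}\label{expansion}
Z(\tau)=\frac1a\sum_{\chi\in\CE_a}\chi^\CA([\tau])\,\varepsilon_\chi\chi.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(2)]
The $[\tau]$ span the part of $\CA_a$ of cohomological degree $0$. The
$\chi^\CA$ are linearly independent and vanish in the other degrees. So by
\eqref{expansion} the $Z(\tau)$ have the same span as $\CE_a$. Those of type
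$(a,b)$ thus span $\CC_{a,b}(\bH,s)$, resp.\ $\CC_{a,b}(\bH,1)$. We conclude by
Proposition \ref{descent} and Lemma \ref{Euclid}.
\end{proof}

\section{Comparison of $\bG$ and $C_{\bG^*}(s)$}\label{comparison}
\subsection*{\hfill A generic algebra\hfill}
\hfill\break

\begin{proposition}\label{crossed}
In both cases of Section \ref{series}, $\CS$ is monoidally equivalent to
$\mathrm{SBim}\rtimes\Lambda$, where $\Lambda$ acts on bimodules through its
action on $V$. The equivalence respects the indexation of the indecomposable
objects by $\tilde W_\lambda$.
\end{proposition}
\begin{proof}
We first choose associative isomorphisms
$I_\omega*I_{\omega'}\simeq I_{\omega\omega'}$ for $\omega,\omega'\in\Lambda$.
If $N=1$ this is clear, since the $I_\omega$ are the constant sheaves on the
components of the group $N_\Gamma(\bB)$. If $\bH$ is connected we use a
Whittaker model, as Lusztig and Yun do in degree $0$.

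Let $\bU^-$ be opposite to $\bU$. Choose coordinates on the root subgroups of
the negative simple roots such that $F$ permutes them and raises them to powers
of $p$. Let $\CL$ be the pull-back, by the sum of these coordinates, of a
non-trivial Artin--Schreier sheaf attached to $\mathbb F_p$. It is
$F$-invariant, so it extends to a multiplicative local system on
$\bU^-\rtimes\genby F$. Consider the perverse sheaves on $Y$ which are
equivariant for $(\bU^-\rtimes\genby F,\CL)$ and on which $\mu$ acts by
$\lambda\inv$. The open orbit has stabiliser $\mu$. On any other orbit the
stabiliser contains a root subgroup on which $\CL$ is non-trivial. So these
sheaves are the direct sums of copies of one simple object $\mathcal W$.

Right convolution with $I_\omega$ preserves perversity, because
$\Delta_\omega=\nabla_\omega$ and Bruhat cells are affine. We can thus choose
isomorphisms $\mathcal W*I_\omega\simeq\mathcal W$. There is a unique
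isomorphism $I_\omega*I_{\omega'}\simeq I_{\omega\omega'}$ compatible with
these choices, and uniqueness gives associativity.

By Theorem \ref{LY}(1) and (2), $\CS$ is now the crossed product of its part
indexed by $W^0$ with $\Lambda$, acting by conjugation. The pair
$(\Theta,\epsilon)$, with its coalgebra structure, is unique up to a unique
isomorphism. Hence the monoidal functor $\Hom^\bullet(\Theta,-)$ is
$\Lambda$-equivariant. Finally, conjugation by $I_\omega$ acts on
$R=\End^\bullet(\one_\lambda)$ as $\omega$.
\end{proof}

We now take $\bH=\bG$. We conjugate $s$ into the torus $\bT^*$ dual to $\bT$,
and let $\lambda$ correspond to it. Write $\Lambda=A\rtimes\genby\gamma$, with
$A$ of degree $0$ and $\gamma$ of degree $1$. Then $\gamma$ acts on $V$ as
$q\inv\phi$, where $q>1$ is a rational power of $p$ and $\phi$ has finite
order. Let $\CB=\mathrm{SBim}\rtimes A$.

For $t\in k^\times$, twisting bimodules by $t\inv\phi$ is a monoidal
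autoequivalence of $\CB$. Rescaling each graded piece of a bimodule by a power
of $t$ shows that it is isomorphic to the functor $\Phi_t$ which acts as $\phi$
on objects, and as $t^{-j}\phi$ on morphisms of degree $2j$. The functor
$\Phi_t$ makes sense over $\CO=k[t,t\inv]$, with $t$ an indeterminate. We
obtain an $\CO$-linear monoidal category
$$\CS_\CO=(\CB\otimes\CO)\rtimes\genby{\Phi_t}.$$

Fix a multiple $m_0\ge3$ of the order of $\phi$. By Proposition \ref{crossed},
$\CS_\CO$ has the following specialisations.
\begin{itemize}
\item At $t=q^m$, with $m\in1+m_0\BZ$, it is the category $\CS$ of
$(\bG,F^m,\lambda)$. Indeed $\gamma^m$ acts on $V$ as $q^{-m}\phi$.
\item At $t=q\inv$ it is the category $\CS$ of $(\bH_s,F^{*-1})$ with $N=1$.
Indeed the group $\Gamma$ of $\bH_s$ is the centraliser of $s$ in
$\bG^*\rtimes\genby{F^*}$. The automorphism of $X(\bT)=Y(\bT^*)$ induced by
conjugation by $F$ is $\beta\mapsto\beta\circ F\inv$, which is the one induced
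by $F^{*-1}$. So $F\mapsto F^{*-1}$ identifies $\tilde W_\lambda$ with the
group $\tilde W$ of $\bH_s$. The space $X(\bT^*)\otimes k$ is dual to $V$. We
identify it with $V$ by a form invariant under the Weyl group and $\phi$. Then
$\gamma$ acts on it as $q\phi$.
\end{itemize}
We call these values of $t$ \emph{admissible}. The construction of Section
\ref{series}, applied to $\CS_\CO$, gives $\CO$-algebras
$\CA^\CO_{a,0}\subset\CA^\CO_a$. Their formation commutes with specialisation,
since they are defined as cokernels.

\begin{lemma}\label{flat}
These algebras are free of finite rank over the local ring of $\CO$ at each
admissible value.
\end{lemma}
\begin{proof}
Each graded piece of $\CA^\CO_{a,b}$ is a finitely generated $\CO$-module,
because it suffices to let $K$ run over the $I_w$ of degree $b$. Consider an
admissible value. Conjugation by $I_\gamma$ fixes $X_a$ up to isomorphism, so
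$\CT^b(X_a)\simeq\CT^0(X_a)$. By Proposition \ref{coend} the fibre of
$\CA^\CO_{a,b}$ lies in a range of degrees independent of the value. Since the
fibre is evenly graded, its dimension is the scalar square of the virtual
character of $\CT^0(X_a)$. By Theorem \ref{LY}(2) and \eqref{orth}, this number
does not depend on the value. As there are infinitely many admissible values,
it is the generic rank. So every graded piece has its generic dimension at
every admissible value, which proves the lemma.
\end{proof}

Let $\mathbb K$ be an algebraic closure of $k(t)$. Call a place of $\mathbb K$
over $k$ admissible if it sends $t$ to an admissible value. We apply Tits'
deformation theorem \cite[7.4.6]{GP}. It shows that $\CA^\CO_a\otimes\mathbb K$
is semi-simple, and that its irreducible characters take on $\CA^\CO_a$ values
which are finite at any admissible place $\mathfrak p$. It also shows that
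evaluation at $\mathfrak p$ is a bijection from the set $\mathcal I_a$ of these
characters to the irreducible characters of the specialised algebra. If
$\psi\in\mathcal I_a$ specialises to $\chi^\CA$, we put
$\psi_{\mathfrak p}=\varepsilon_\chi\chi$. The same applies to $\CA^\CO_{a,0}$,
with a set $\mathcal I^0_a$ and characters of the groups $\bH^u$.

\subsection*{\hfill Independence of the parameter\hfill}
\hfill\break

\begin{proposition}\label{constant}
Let $a>0$ and $b\ge0$. The matrix of $D_{a,b}\inv\circ\pr_b$ in the bases
$(\psi_{\mathfrak p})_{\psi\in\mathcal I_a}$ and
$(\psi_{\mathfrak p})_{\psi\in\mathcal I_{a+b}}$ does not depend on the
admissible place $\mathfrak p$.
\end{proposition}
\begin{proof}
We need a bound on denominators.
\begin{lemma}\label{integral}
There is an integer $r_0$, depending on $\bG$, $a$ and $b$ but not on $F$, with
the following property. For irreducible characters $\chi\in\CC_a$ and
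$\chi'\in\CC_{a+b}$ attached to $\bG$, the algebraic number
$\langle D_{a,b}\inv\pr_b\chi,\chi'\rangle$ is integral at all primes $r>r_0$.
\end{lemma}
\begin{proof}
Let $W$ be the Weyl group of $\bG$. Take $r_0$ larger than $p$, $a+b$, $|W|$
and the orders of the groups $Z\bL/(Z\bL)^0$, where $\bL$ runs over the
connected reductive subgroups of maximal rank. Put $w=F^{a+b}$ and
$\varphi=D_{a,b}\inv\pr_b\chi$, a class function on $E_w$.

By Brauer's theorem the trivial character of $E_w$ is an integral combination
of characters induced from nilpotent subgroups. Such a subgroup is the product
of an $r$-group $Q\subset\bG^w$ and a group of order prime to $r$. So it
suffices to show that, for $x\in E_w$ centralising $Q$, the function
$z\mapsto\varphi(xz)$ is a combination of characters of $Q$ with algebraic
integers as coefficients. This function is zero unless $x$ has a lift
$v\in\Gamma_b$. In that case put $u=wv\inv$. Then $u$ and $v$ centralise $Q$,
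and $\varphi(xz)=\chi(uz\inv,vz)$.

Since $r\nmid p|W|$, the group $Q$ lies in a maximal torus
\cite[II, 5.19]{SS}. By the choice of $r_0$ it lies in the connected centre
$\bS$ of $C_\bG(Q)^0$. This torus is stable under $u$ and $v$. Let $S_0$ be the
group of $r$-elements of $\bS$ killed by powers of $u-1$ and of $v-1$. It
contains $Q$, and it has a complement stable under $u$ and $v$ in the group of
all $r$-elements. By Lang's theorem $u-1$ is therefore surjective on $S_0$. For
each $z\in Q$ choose $h_z\in S_0$ such that $h_zuh_z\inv=zu$.

The $h_z$ lie in a finite subgroup of $S_0$ stable under $u$ and $v$. On this
subgroup $u$ and $v$ have orders which are powers of $r$. On the other hand
$u^bv^{-a}\in N_\bG(\bS)$ acts with order dividing $|W|$, so it acts trivially.
As $r\nmid a$, it follows that $v$ acts there as some power $u^j$. Hence
$h_zvh_z\inv=z^jv$. Conjugating by $h_z$ we get
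$\varphi(xz)=\chi(u,vz^{j+1})$, which has the required form.
\end{proof}

Let $\tau$ be a triple in $\CS_\CO$ of type $(a,b')$, with $b\le b'<a+b$. Put
$z(\tau)=(a\inv\psi([\tau]))_{\psi\in\mathcal I_a}$. Let $z^+(\tau)$ be the
analogous vector for $\tau^+$ if $b'=b$, and $0$ otherwise. By
\eqref{expansion} and Proposition \ref{descent}, the matrix $M_{\mathfrak p}$
of the statement sends the value of $z(\tau)$ at $\mathfrak p$ to the value of
$z^+(\tau)$. Moreover the values of the $z(\tau)$ span $k^{\mathcal I_a}$.

Choose triples whose vectors form a basis at a given place $\mathfrak p_0$. Let
$M$ be the matrix over $\mathbb K$ such that $Mz(\tau)=z^+(\tau)$ for these
triples. It takes the value $M_{\mathfrak p}$ at $\mathfrak p=\mathfrak p_0$,
and at all places above all but finitely many admissible values. The second
property shows that $M$ does not depend on $\mathfrak p_0$. So $M$ takes the
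value $M_{\mathfrak p}$ at every admissible place.

Let $g\in k(t)$ be a coefficient of the minimal polynomial of an entry of $M$.
It remains to show that $g$ is constant. For $m\in1+m_0\BZ$, the number
$g(q^m)$ is, up to sign, an elementary symmetric function of numbers
$\pm\langle D_{a,b}\inv\pr_b\chi,\chi'\rangle$ attached to $(\bG,F^m)$. These
have modulus at most $1$, since $D_{a,b}\inv$ multiplies scalar products by
$a/(a+b)$. By Lemma \ref{integral} they are integral outside a fixed finite set
of primes. So the $g(q^m)$ are algebraic, bounded, and integral outside this
set. In particular $g$ has algebraic coefficients.

Suppose that $g$ has a pole $\alpha\ne0,\infty$. Write $g=g_1/g_2$ with
polynomials satisfying $h_1g_1+h_2g_2=1$, so that $1/g_2=h_1g+h_2$. Then
$1/g_2(q^m)$, and hence $1/(q^m-\alpha)$, is an $S$-integer for all $m$, where
$S$ is a suitable finite set of places of a number field. Enlarging $S$, both
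$q^m/\alpha$ and $1-q^m/\alpha$ are $S$-units for all $m\in1+m_0\BZ$. This
contradicts the theorem of Siegel and Mahler that $x+y=1$ has finitely many
solutions in $S$-units \cite[Chapter 8]{La}. Thus $g$ is a Laurent polynomial.
It is bounded on the $q^m$ as $m\to\pm\infty$, so it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Choose a place $\mathfrak p$ above $t=q$ and a place $\mathfrak p'$ above
$t=q\inv$. Define linear isometries $J_a$ and $J^0_a$ by
$\psi_{\mathfrak p}\mapsto\psi_{\mathfrak p'}$, for $\psi$ in $\mathcal I_a$ and
$\mathcal I^0_a$ respectively. They send the irreducible characters attached to
$(\bG,s)$ to those attached to $(\bH_s,1)$, up to sign. Recall that the spaces
attached to $F^{*-1}$ and to $F^*$ were identified in Section \ref{pairs}.

By Proposition \ref{constant} the $J_a$ intertwine the maps
$D_{a,b}\inv\circ\pr_b$. So they match the orthogonal complements of their
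kernels, which are $\CC_{a,b}(\bG,s)$ and $\CC_{a,b}(\bH_s,1)$. By Lemma
\ref{Euclid} they commute with all Shintani descents.

By Frobenius reciprocity, the coefficient of $\psi^0_{\mathfrak p}$ in
$\Res\psi_{\mathfrak p}$ is the multiplicity of $\psi^0\in\mathcal I^0_a$ in
the restriction of $\psi\in\mathcal I_a$. This does not depend on the place,
hence $\Res\circ J_a=J^0_a\circ\Res$.

The coefficient of $\psi^0_{\mathfrak p}$ in the virtual character of
$\CT^0(I_w)$ is the value of $\psi^0$ on the projector $X_a\to I_w\to X_a$. This
is an integer independent of the place. With Theorem \ref{LY}(2) it follows
that $J^0_a$ sends the character $\rho_w$ of $\bG$ to the character $\rho_w$ of
$\bH_s$. We have $(-1)^{l(w)}=\varepsilon_\bG\varepsilon_{\bT_w}$ and
$(-1)^{l^0(w)}=\varepsilon_{\bH_s^0}\varepsilon_{\bT_w}$. So \eqref{rho} gives
$$J^0_a\bigl(\varepsilon_\bG R^\bG_{\bT^*_w}(s)\bigr)=
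\varepsilon_{\bH_s^0}R^{\bH_s}_{\bT^*_w}(1).$$

It remains to check the signs. On each side consider
$\sum_w(-1)^{l^0(w)}|\bT^w|\inv\rho_w$, the sum being over the elements of
$\tilde W_\lambda$ of degree $a$. Dual tori have the same number of rational
points, so $J^0_a$ matches these two functions. By the expression of the
regular character in terms of Deligne--Lusztig characters \cite[7.5]{DL}, each
of them has a positive scalar product with every irreducible character of the
series. Hence $J^0_a$ sends irreducible characters to irreducible characters,
and by the last display it is a Jordan decomposition. Since
$\Res\circ J_a=J^0_a\circ\Res$, the map $J_a$ also sends irreducible characters
to irreducible characters.
\end{proof}

\begin{thebibliography}{BHLZ}
\bibitem[BHLZ]{BHLZ} A.~Beliakova, K.~Habiro, A.~Lauda and M.~\v Zivkovi\'c,
Trace decategorification of categorified quantum $\mathfrak{sl}_2$,
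Math. Ann. 367 (2017).
\bibitem[BN]{BN} D.~Ben-Zvi and D.~Nadler, Secondary traces, arXiv:1305.7177.
\bibitem[Bo]{Bo} C.~Bonnaf\'e, Sur les caract\`eres des groupes r\'eductifs
finis \`a centre non connexe, Ast\'erisque 306 (2006).
\bibitem[CS]{CS} M.~Cabanes and B.~Sp\"ath, On semisimple classes and component
groups in type $\mathsf D$, arXiv:2209.13922.
\bibitem[DL]{DL} P.~Deligne and G.~Lusztig, Representations of reductive groups
over finite fields, Ann. of Math. 103 (1976).
\bibitem[De]{De} T.~Deshpande, Shintani descent for algebraic groups and almost
characters of unipotent groups, arXiv:1504.06198.
\bibitem[DM]{DM} F.~Digne and J.~Michel, Commutation of Shintani descent and
Jordan decomposition, arXiv:2007.08819.
\bibitem[DM2]{DM2} F.~Digne and J.~Michel, Centralisers of semisimple elements
are semidirect products, arXiv:2512.19164.
\bibitem[E1]{E1} A.~Eteve, Free monodromic Hecke categories and their
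categorical traces, arXiv:2412.13323.
\bibitem[E2]{E2} A.~Eteve, Jordan decomposition, categorical traces and
Deligne--Lusztig theory, arXiv:2501.04113.
\bibitem[E3]{E3} A.~Eteve, Generic unipotent representations of finite
reductive groups, arXiv:2611.16014.
\bibitem[GRV]{GRV} D.~Gaitsgory, N.~Rozenblyum and Y.~Varshavsky, Applications
of (higher) categorical trace II: Deligne--Lusztig theory, arXiv:2603.26957.
\bibitem[GP]{GP} M.~Geck and G.~Pfeiffer, Characters of finite Coxeter groups
and Iwahori--Hecke algebras, Oxford University Press, 2000.
\bibitem[La]{La} S.~Lang, Fundamentals of Diophantine geometry, Springer, 1983.
\bibitem[L]{L} G.~Lusztig, Unipotent representations as a categorical centre,
Represent. Theory 19 (2015).
\bibitem[LY]{LY} G.~Lusztig and Z.~Yun, Endoscopy for Hecke categories,
character sheaves and representations, Forum Math. Pi 8 (2020); revised
version, arXiv:1904.01176.
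\bibitem[Re]{Re} W.~Reeves, Unipotent representations and the categorical trace
of Frobenius, arXiv:2609.39721.
\bibitem[SGA5]{SGA5} A.~Grothendieck et al., Cohomologie $\ell$-adique et
fonctions $L$, Lecture Notes in Math. 589, Springer, 1977.
\bibitem[Sh]{Sh} T.~Shoji, Character sheaves and almost characters of reductive
groups I, II, Adv. Math. 111 (1995).
\bibitem[SS]{SS} T.~A.~Springer and R.~Steinberg, Conjugacy classes, in Lecture
Notes in Math. 131, Springer, 1970.
\end{thebibliography}
\end{document}
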